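\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Relative GIT and Murphy's Law on a Single Surface]{Relative Geometric Invariant Theory and Murphy's Law on a Single Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

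\begin{abstract}
We construct one simply connected smooth projective surface $Y$ over $\QQ$, with one polarization, such that every projective scheme over $\QQ$ is isomorphic to a union of connected components of a moduli space of stable vector bundles on $Y$. Thus a connected complex projective scheme is a component of a moduli space of sheaves on $Y$ if and only if it is defined over $\overline{\QQ}$. The same holds on a generically finite cover of any regular variety over $\QQ$ of dimension at least two and, for torsion free sheaves, on a smooth hypersurface.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

\begin{say} {\sl Motivation: the fibers of a universal moduli space}.
In \cite{Hu}, Hu developed a relative version of geometric invariant theory and used it to assemble the moduli spaces of semistable sheaves on all stable curves into a universal moduli space over $\overline{M_g}$. He proposed to do the same over moduli spaces of surfaces of general type. Up to automorphisms, the fibers of such a space are Simpson's moduli schemes $M_Y(P)$ of semistable sheaves with Hilbert polynomial $P$ on a fixed polarized variety $(Y,H)$ \cite{Simpson94}. One would like to know what these fibers can look like. The familiar cases are well behaved.
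\begin{enumerate}
\item On a smooth curve, the moduli spaces are irreducible and normal.
\item On a smooth surface with $K_Y\cdot H<0$, they are smooth at every stable torsion free sheaf.
\item On any smooth surface, for fixed rank and determinant, they are irreducible and normal once the discriminant is large (\cite{GieserkerLi}, \cite{OGrady}).
\end{enumerate}

\medskip\noindent
{\bf Question.} Fix $(Y,H)$ and let $P$ vary. Which schemes occur as connected components of the $M_Y(P)$?
\medskip

If $(Y,H)$ is defined over $\overline{\QQ}$, then every component is a projective scheme defined over $\overline{\QQ}$. We prove that, already for surfaces, there is in general no other restriction.
\end{say}

\begin{defn}
Let $(Y,H)$ be a polarized smooth projective variety over a field $k\subset\CC$, and let $Z$ be a nonempty projective scheme over $\QQ$. We say that $(Y,H)$ {\sl realizes} $Z$ if, for some $P$, the scheme $Z_k$ is isomorphic to an open and closed subscheme of $M_Y(P)$ consisting of stable sheaves. If these sheaves are locally free, we say that $Z$ is realized {\sl by vector bundles}.
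\end{defn}

\begin{thm}\label{thm:A}
There is a simply connected smooth projective surface $Y$ of general type over $\QQ$, with a polarization $H$, which realizes every projective $\QQ$-scheme by vector bundles.

More generally, let $V$ be a smooth projective variety over $\QQ$ with $\dim V\ge2$ and $H^1(V,\cO_V)=0$. Then some smooth generically finite cover $Y$ of $V$, with the same fundamental group as $V$, realizes every projective $\QQ$-scheme by vector bundles.
\end{thm}

The scheme $Z$ may be reducible, nonreduced or disconnected, and the isomorphism is one of schemes. If we allow torsion free sheaves and a larger dimension, the Picard group can be $\mathbb Z$.

\begin{thm}\label{thm:B}
There is a smooth hypersurface in $\PP^{17}_{\QQ}$ which realizes every projective $\QQ$-scheme.
\end{thm}

\begin{cor}\label{cor:intro}
Let $Y$ be the surface of Theorem \ref{thm:A}, viewed over $\CC$.
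\begin{enumerate}
\item A connected complex projective scheme is isomorphic to a connected component of some $M_Y(P)$ if and only if it can be defined over $\overline{\QQ}$.
\item The group $\operatorname{Gal}(\overline{\QQ}/\QQ)$ acts faithfully on the set of stable bundles $E$ on $Y$ with $\Ext^1(E,E)=0$.
\item Every finitely presented group is the fundamental group of a connected component of some $M_Y(P)$.
\end{enumerate}
\end{cor}

The components survive when $Y$ moves in its family of complete intersections, so they give constant pieces of the universal moduli space (Theorem \ref{thm:family}).

\begin{say} {\sl Murphy's law (local as opposed to global)}.
Vakil \cite{Vakil} proved that every singularity type defined over $\mathbb Z$ occurs, up to a smooth factor, on moduli spaces of stable sheaves. Payne \cite{Payne} proved the same for toric vector bundles. These are local statements, and they do not control connected components.

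The global examples known to us are of two kinds. First, there are disconnected moduli spaces. Coskun, Huizenga and Kopper \cite{CHK} found arbitrarily many components in rank two, on surfaces which change with the number of components. Coskun and Huizenga \cite{CH} did so on very general blow-ups of the plane, assuming the SHGH conjecture. Tikhomirov and Vassiliev \cite{TV} gave a disconnected example on the quadric threefold. Second, a given variety $Z$ can be made to appear on an ambient variety built from $Z$. For instance, Reede and Zhang \cite{RZ} realize a smooth $Z$ on its own Hilbert square. In Theorem \ref{thm:A} the surface and the polarization are chosen before $Z$.
\end{say}

\begin{say} {\sl Relative GIT and the plan of the proof}.
Part I is linear algebra. We write $Z$ as a space of configurations of subspaces modulo $GL_r$, combining von Staudt's constructions with a variant of Reineke's argument \cite{Reineke}. We then store the configuration in a filtration indexed by $\NN^4$. The idea of storing incidences in filtered or graded data appears in \cite{Payne} and \cite{Erman}. Stability comes from the principle of relative GIT (\cite{Reichstein}, \cite{Hu}): a heavily weighted projective frame decides the stability of everything that lies over it.

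Such filtrations are the torus fixed points of a Quot scheme of points on $\mathbb A^4$, and fixed loci are not usually connected components. In Part II we replace the origin of $\mathbb A^4$ by an abelian fourfold whose four normal directions are independent line bundles of degree zero. This forces every deformation to be graded, and Theorem \ref{thm:B} follows. To reach a surface, we convert the simple constituents of our sheaves into $\mu$-stable bundles of equal slope. The constituents form a bounded family which does not depend on $Z$, so one complete intersection serves for all $Z$.
\end{say}

\begin{say} {\sl Conventions}.
Varieties are geometrically integral. ``Stable'' means Gieseker stable, which is Simpson's $p$-stable, and ``$\mu$-stable'' refers to slope. Stability is always tested over $\CC$. Artin rings are local $\CC$-algebras of finite dimension. Derived categories are bounded, and $(\ )^\vee$ is the derived dual.
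\end{say}

\bigskip
\begin{center}{\bf I. Relative GIT}\end{center}

\section{Configurations of subspaces}

\begin{say}\label{say:config}
A {\sl configuration datum} consists of an integer $r$, integers $0\le d_0,\dots,d_m\le r$ with $d_0=\dots=d_r=1$, and a subset $\Gamma\subset\{0,\dots,m\}^2$ containing the diagonal. A {\sl configuration} in a vector bundle $U$ of rank $r$ is a list of subbundles $U_j$ of rank $d_j$ such that $U_i\subset U_j$ for $(i,j)\in\Gamma$. Configurations in the trivial bundle are represented by a projective scheme $I$. The first $r+1$ members give a $GL_r$-equivariant morphism
$$\pi:I\longrightarrow(\PP^{r-1})^{r+1}.$$
The {\sl standard frame} $\mathbf e$ is the point of the target given by the lines through $e_1+\dots+e_r$ and $e_1,\dots,e_r$.
\end{say}

\begin{lem}\label{lem:staudt} {\rm(von Staudt)}
If $r\ge3$, every subspace of $\QQ^r$ is obtained from the standard frame by finitely many sums and intersections.
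\end{lem}

\begin{proof}
Coordinate subspaces are obtained in this way. For distinct $1,i,j$, so is the line through $e_1+e_i+e_j$, since it is the intersection of $\langle e_1,e_i,e_j\rangle$ with the span of $e_1+\dots+e_r$ and the remaining $e_l$. Thus we have a frame in the plane $\PP\langle e_1,e_i,e_j\rangle$. The classical ruler constructions of the field operations in this plane give every line $\langle e_1+ae_i\rangle$ with $a\in\QQ$. The line through $e_1+\sum_{i\ge2}a_ie_i$ is the intersection, over $i\ge2$, of the hyperplanes $\langle e_1+a_ie_i,\ e_l\ (l\ne1,i)\rangle$. By symmetry we obtain all lines, hence all subspaces.
\end{proof}

\begin{prop}\label{prop:config}
For every nonempty projective $\QQ$-scheme $Z$ there is a configuration datum such that the scheme-theoretic fiber $\pi^{-1}(\mathbf e)$ is isomorphic to $Z$.
\end{prop}

\begin{proof}
After a Veronese embedding, $Z$ is cut out by quadrics in the space of lines of $W=\QQ^n$, with $n\ge2$. Let $f_1,\dots,f_n$ be a basis of $W$, and identify $W\otimes W$ with $\QQ^r$, where $r=n^2$. Put $W_i=W\otimes f_i$ and $W_0=W\otimes(f_1+\dots+f_n)$. Let $\Sigma$ be the space of symmetric tensors annihilated by the quadrics of $Z$.

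By Lemma \ref{lem:staudt} there is a list of subspaces which begins with the standard frame, contains $W_0,\dots,W_n,\Sigma$, and in which each later term is the sum or the intersection of two earlier terms. For each term introduce a member of the datum with the same dimension. Require it to contain the two earlier members in the case of a sum, and to be contained in them in the case of an intersection. Over any base, a subbundle contained in another of the same rank equals it. Hence, over $\pi^{-1}(\mathbf e)$, these members are the given constant subspaces.

Now add lines $\lambda_0,\dots,\lambda_n,\lambda$ and a member $\Pi$ of dimension $n$, subject to
$$\lambda_i\subset W_i,\quad \lambda_i\subset\Pi\quad(0\le i\le n),\qquad \lambda\subset\Sigma,\quad\lambda\subset\Pi .$$
Work over a local ring. Then $\lambda_0$ is spanned by $v\otimes\sum f_i$, and $\lambda_i$ by $v_i\otimes f_i$ for $i\ge1$, where $v$ and the $v_i$ are unimodular. Comparing ranks gives $\Pi=\lambda_1\oplus\dots\oplus\lambda_n$. The inclusion $\lambda_0\subset\Pi$ says that $v$ is a unit multiple of each $v_i$. So $\Pi=v\otimes W$, and $\lambda$ is spanned by $v\otimes w$ with $w$ unimodular. This tensor is symmetric exactly when $w$ is a unit multiple of $v$, and it then lies in $\Sigma$ exactly when the quadrics vanish on $v$. Therefore the configuration is determined by the line through $v$, which is an arbitrary point of $Z$.
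\end{proof}

\section{A relative GIT for filtered spaces}

\begin{defn}\label{defn:filtered}
A {\sl filtered space} $U_\bullet$ over a scheme $T$ is a vector bundle $U$ with subbundles $U_\chi$, $\chi\in\NN^4$, such that $U_\chi\subset U_{\chi'}$ whenever $\chi\le\chi'$ coordinatewise, and $U_\chi=U$ for all but finitely many $\chi$. Its {\sl type} is the collection of the ranks of $U$ and of the $U_\chi$. Morphisms are linear maps preserving each $U_\chi$. A sequence is {\sl exact} if it is exact on every $U_\chi$, and so also on $U$.

Over $\CC$, for a subspace $U'\subset U$ put
$$\ell(U')=\sum_\chi\dim U'/(U'\cap U_\chi).$$
We call $U_\bullet$ {\sl stable} if $\ell(U)>0$ and $\ell(U')/\dim U'>\ell(U)/\dim U$ for all $0\ne U'\subsetneq U$.
\end{defn}

With $r=\dim U$, the last inequality is Mumford's criterion for a collection of subspaces:
\begin{equation}\label{eq:mumford}
\sum_\chi\Bigl(\dim(U'\cap U_\chi)-\tfrac1r\dim U'\,\dim U_\chi\Bigr)<0 .
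\end{equation}

\begin{prop}\label{prop:filtered}
For every nonempty projective $\QQ$-scheme $Z$ there is a filtered space $U^Z_\bullet$ over $Z$, of constant type, with the following properties.
\begin{enumerate}
\item All its complex fibers are stable.
\item For every Artin ring $R$, pull-back is a bijection from $Z(R)$ to the set of isomorphism classes of filtered spaces over $R$ whose closed fiber is isomorphic to a fiber of $U^Z_\bullet$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the datum of Proposition \ref{prop:config}, and let $n_0$ be the number of its members outside the frame. Fix $s>r^2(n_0+2)$. For each of the $r+1$ lines of the frame, add $s-1$ further lines required to be contained in it. This does not change $I$. We keep the notation of \ref{say:config} for the enlarged datum.

Write $\chi=(a,b)$ with $a,b\in\NN^2$, let $|a|$ be the sum of the coordinates, and put $\alpha_j=(j,m-j)$. To a configuration $(U_j)$ we attach
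$$U_{(a,b)}=\begin{cases}
0&\text{if }|a|<m,\ |b|<m,\\
U_i&\text{if }a=\alpha_i,\ |b|<m,\\
U_j&\text{if }|a|<m,\ b=\alpha_j,\\
U_j&\text{if }a=\alpha_i,\ b=\alpha_j,\ (i,j)\in\Gamma,\\
U&\text{otherwise.}
\end{cases}$$
This is a filtered space. Conversely, consider any filtered space of the same type, over any base. Comparison of ranks gives $U_{(\alpha_i,b)}=U_{(\alpha_i,0)}$ for $|b|<m$, and $U_{(a,\alpha_j)}=U_{(0,\alpha_j)}$ for $|a|<m$. For $(i,j)\in\Gamma$ it gives
$$U_{(\alpha_i,0)}\subset U_{(\alpha_i,\alpha_j)}=U_{(0,\alpha_j)}.$$
Taking $i=j$ shows that $U_{(\alpha_j,0)}=U_{(0,\alpha_j)}$. So filtered spaces of this type are the same thing as configurations. Let $U^Z_\bullet$ correspond to the universal configuration over $Z=\pi^{-1}(\mathbf e)$.

If $r+1$ lines in $R^r$ are in general position modulo the maximal ideal, an element of $GL_r(R)$, unique up to a scalar, carries them to the standard frame. This proves (2).

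For (1), the left side of \eqref{eq:mumford} is $\sum_jw_j\sigma_j$, where
$$\sigma_j=\dim(U'\cap U_j)-\tfrac1r d_j\dim U',\qquad w_j=m(m+1)+\#\{i:(i,j)\in\Gamma\}.$$
We have $|\sigma_j|\le r$ and $1\le w_j/(m(m+1))\le1+1/m$. A proper nonzero subspace $U'$ contains at most $\dim U'$ lines of the frame, so the $\sigma_j$ of one copy of the frame add up to at most $-1/r$. Hence
$$\frac1{m(m+1)}\sum_jw_j\sigma_j\le\sum_j\sigma_j+\frac{(m+1)r}{m}\le-\frac sr+n_0r+2r<0 .\qedhere$$
\end{proof}

\begin{rem}
Repeating the frame replaces a linearization $M$ on $I$ by one close to $\pi^*L^{s}\otimes M$, where $L$ is the symmetric linearization on $(\PP^{r-1})^{r+1}$. The stable locus of $L$ is the orbit of $\mathbf e$. Thus (1) is an instance of the comparison of stabilities in \cite{Reichstein} and \cite{Hu}. We checked it directly because the weights $w_j$ also depend on $s$.
\end{rem}

\section{From filtered spaces to connected components}

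\begin{say}\label{say:axioms}
Let $(Y,H)$ be a polarized smooth projective variety over $k\subset\CC$. Suppose that to each filtered space $U_\bullet$ over a noetherian $k$-scheme $T$ we attach a $T$-flat coherent sheaf $\EE(U_\bullet)$ on $T\times Y$. We assume that $\EE$ is a linear functor which commutes with pull-back, and with restriction of scalars from an Artin ring to $\CC$. Consider the following conditions over $T=\Spec\CC$.
\begin{enumerate}
\item[(R1)] $\EE$ is exact and fully faithful.
\item[(R2)] Every extension of $\EE(U''_\bullet)$ by $\EE(U'_\bullet)$ is the image of an exact sequence $0\to U'_\bullet\to U_\bullet\to U''_\bullet\to0$.
\item[(R3)] The Hilbert polynomial of $\EE(U_\bullet)$ depends only on the type of $U_\bullet$, and $\EE(U_\bullet)$ is stable if $U_\bullet$ is.
\end{enumerate}
\end{say}

\begin{prop}\label{prop:criterion}
If {\rm(R1)--(R3)} hold, then the family $\EE(U^Z_\bullet)$ identifies $Z_k$ with an open and closed subscheme of some $M_Y(P)$.
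\end{prop}

\begin{proof}
By (R3) the family defines a morphism $\phi:Z_k\to M_Y(P)$ with values in the stable locus. It is proper, so it suffices to show that $\phi_\CC$ is an open immersion. For an Artin ring $R$, the $R$-points of $M_Y(P)$ centered at a stable sheaf are the isomorphism classes of its flat deformations \cite[Theorem 4.5.1]{HL}. By (R1), an isomorphism between $\EE(U_\bullet)$ and $\EE(U'_\bullet)$ over $R$ comes from an $R$-linear isomorphism of filtered spaces. So $\phi$ is injective on $R$-points, by Proposition \ref{prop:filtered}(2).

Let $z\in Z(\CC)$, let $W_\bullet$ be the fiber of $U^Z_\bullet$ at $z$, and let $\mathcal E$ be a flat deformation of $E=\EE(W_\bullet)$ over $R$. Choose a composition series of ideals $R=\mathfrak a_0\supset\mathfrak a_1\supset\dots\supset\mathfrak a_l=0$, and generators $t_i$ of $\mathfrak a_i/\mathfrak a_{i+1}$ with $t_0=1$. Flatness gives exact sequences of sheaves on $Y_\CC$
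$$0\to\mathfrak a_{i+1}\mathcal E\to\mathfrak a_i\mathcal E\to E\to0 .$$
By (R2) and descending induction, they are the images of exact sequences $0\to U^{i+1}_\bullet\to U^i_\bullet\to W_\bullet\to0$. By (R1), the ring $R$ acts on $U_\bullet=U^0_\bullet$, and $t_i$ maps $U_\bullet$ into $U^i_\bullet$ and induces the identity on the quotients $W_\bullet$.

Let $\Theta$ be any of the exact functors $U$, $U_\chi$, $U/U_\chi$. Then $\Theta(U_\bullet)$ has dimension $l\cdot\dim\Theta(W_\bullet)$, and it is generated over $R$ by lifts of a basis of $\Theta(W_\bullet)$. Hence it is free, with reduction $\Theta(W_\bullet)$. So $U_\bullet$ is a filtered space over $R$ with closed fiber $W_\bullet$, and $\mathcal E\cong\EE(U_\bullet)$. By Proposition \ref{prop:filtered}(2) it comes from an $R$-point of $Z$.

Thus $\phi_\CC$ is injective on closed points and induces isomorphisms of completed local rings. It is therefore an open immersion.
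\end{proof}

\bigskip
\begin{center}{\bf II. Universal Moduli}\end{center}

\section{Sheaves along a rigid abelian fourfold}

\begin{say}\label{say:B}
Let $C\subset\PP^2_\QQ$ be the elliptic curve $y^2+y=x^3-x$, with origin $o$. The point $p=(0,0)$ has infinite order. Let $B$ be the blow-up of $\PP^2$ at $p,2p,\dots,9p$, with exceptional curves $\varepsilon_1,\dots,\varepsilon_9$, and identify $C$ with its strict transform. The normal bundle $N=\cO_C(C)\cong\cO_C(45(o-p))$ has degree zero and infinite order. In particular $C$ is nef, and $h^0(\cO_B(jC))=1$ for all $j\ge0$.

On $B^4$ let $D_i$ be the preimage of $C$ under the $i$th projection, and let $A=D_1\cap\dots\cap D_4=C^4$. For $\chi\in\NN^4$ put
$$\chi D=\sum\chi_iD_i,\qquad N_\chi=\cO(-\chi D)|_A=N^{-\chi_1}\boxtimes\dots\boxtimes N^{-\chi_4}.$$
The $N_\chi$ are distinct elements of $\Pic^0(A)$, so there is no nonzero map between two different ones.
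\end{say}

\begin{say}\label{say:ringel}
We shall use a standard lemma twice \cite[1.2]{Ringel}. Suppose that the members of a set of coherent sheaves have only scalar endomorphisms, and that there are no nonzero maps between distinct members. Then their iterated extensions form a full subcategory closed under kernels and cokernels, and the given sheaves are its simple objects.

Let $\mathcal Q$ be the category so obtained from the $N_\chi$ on $B^4_\CC$. Let $\mathcal A$ be the abelian category of triples $(U,Q,\varphi)$, where $U$ is a finite dimensional vector space, $Q\in\mathcal Q$, and $\varphi:U\otimes\cO_{B^4}\to Q$ is any map.
\end{say}

\begin{say}\label{say:Q}
For a filtered space $U_\bullet$ over $T$, define sheaves on $T\times B^4$ by
$$K(U_\bullet)=\sum_\chi U_\chi\boxtimes\cO(-\chi D)\subset U\boxtimes\cO,\qquad Q(U_\bullet)=(U\boxtimes\cO)/K(U_\bullet).$$
The quotient is supported on $T\times A$. Near a point of $A$, local equations $x_i$ of the $D_i$ define a smooth map to $\mathbb A^4$, and $Q(U_\bullet)$ is the pull-back of the graded module $\bigoplus_\chi(U/U_\chi)\,x^\chi$. By flatness of this map we obtain the following facts.
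\begin{enumerate}
\item $Q(U_\bullet)$ has a filtration with factors $(U/U_\chi)\boxtimes N_\chi$. It is flat over $T$, and the functor $Q$ is exact and commutes with base change.
\item Over $\CC$, the space $U_\chi$ consists of those $u$ for which $u\otimes\cO(-\chi D)\subset K(U_\bullet)$.
\item Over $\CC$, the image of $U'\otimes\cO$ in $Q(U_\bullet)$ has length $\ell(U')$ in $\mathcal Q$, for every subspace $U'\subset U$.
\end{enumerate}
\end{say}

The next lemma is the point at which gradings become an open condition.

\begin{lem}\label{lem:graded}
The functor $U_\bullet\mapsto(U,Q(U_\bullet))$ is an equivalence from filtered spaces over $\CC$ to the triples in $\mathcal A$ with $\varphi$ surjective. A sequence of filtered spaces is exact if and only if its image is.
\end{lem}

\begin{proof}
Full faithfulness follows from \ref{say:Q}(2). Let $\varphi:U\otimes\cO\to Q$ be surjective, with kernel $K$. We show by induction on the length of $Q$ that $K$ has the form $K(U_\bullet)$. Choose a simple subobject $N_\chi\subset Q$, and let $K'$ be its preimage. By induction $K'=K(U'_\bullet)$. Let $\psi:K'\to N_\chi$ be the surjection with kernel $K$.

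The space $\Hom(\cO(-\chi'D),N_\chi)=H^0(A,N_{\chi'}^{-1}\otimes N_\chi)$ is zero for $\chi'\ne\chi$ and is $\CC$ for $\chi'=\chi$. So $\psi$ vanishes on $U'_{\chi'}\otimes\cO(-\chi'D)$ for $\chi'\neq\chi$, and on $U'_\chi\otimes\cO(-\chi D)$ it is given by a nonzero linear form $\lambda$ on $U'_\chi$. For $\chi'<\chi$ we have $\cO(-\chi D)\subset\cO(-\chi'D)$, so $\lambda$ vanishes on $U'_{\chi'}$. Replacing $U'_\chi$ by $\ker\lambda$ therefore gives a filtered space $U_\bullet$ with $K(U_\bullet)\subset K$. The sheaf $K'/K(U_\bullet)\cong N_\chi$ surjects onto $K'/K\cong N_\chi$. Hence $K=K(U_\bullet)$.

Finally, suppose that $U'_\bullet\to U_\bullet\to U''_\bullet$ gives a short exact sequence of triples. By \ref{say:Q}(2) we have $U'_\chi=U'\cap U_\chi$. By \ref{say:Q}(1), $\dim U/U_\chi$ is the multiplicity of $N_\chi$ in $Q$, which is additive. So $U_\chi\to U''_\chi$ is onto. The converse is \ref{say:Q}(1).
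\end{proof}

\section{Murphy's law: first cases}

Embed $B^4$ in $\PP^{17}_\QQ$.

\begin{lem}\label{lem:hyp}
For $e\gg0$, a general hypersurface $Y$ of degree $e$ containing $B^4$ is smooth, and $\Hom(I_{B^4/Y},\xi)=0$ for every $\xi\in\Pic^0(A)$.
\end{lem}

\begin{proof}
Smoothness holds because $2\dim B^4<17$. Let $\mathcal N$ be the normal bundle of $B^4$ in $\PP^{17}$, restricted to $A$. The equation of $Y$ induces a map $f:\mathcal N\to\cO_A(e)$, and for $e\gg0$ every such map arises from some hypersurface. The group in question is the kernel of $f$ on $H^0(\mathcal N\otimes\xi)$.

The pairs $(\xi,[s])$ with $0\ne s\in H^0(\mathcal N\otimes\xi)$ form a family of finite type which does not depend on $e$. Fix $e_0$ such that $\mathcal N^\vee(e_0)$ is globally generated. For each pair there is $f_0:\mathcal N\to\cO_A(e_0)$ with $f_0(s)\ne0$. The multiples of $f_0$ show that $f(s)=0$ imposes at least $h^0(\cO_A(e-e_0))$ conditions on $f$. This number tends to infinity, so a general $f$ kills no $s$.
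\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $Y$ over $\QQ$ as in Lemma \ref{lem:hyp}, and set
$$\EE(U_\bullet)=\ker\bigl(U\boxtimes\cO_Y\to Q(U_\bullet)\bigr).$$
We check the conditions of \ref{say:axioms}. Exactness is clear. Put $E=\EE(U_\bullet)$. Since $H^1(\cO_Y)=0$ and $A$ has codimension at least three, we have $\Hom(E,\cO_Y)=U^*$ and $\Ext^1(E,\cO_Y)=0$. So the inclusion $E\subset U\otimes\cO_Y$ is recovered functorially from $E$, and (R1) follows from Lemma \ref{lem:graded}.

Let $E$ be an extension of $\EE(U''_\bullet)$ by $\EE(U'_\bullet)$, and put $U=\Hom(E,\cO_Y)^*$. By the vanishing of $\Ext^1$, the sequence $0\to U'\to U\to U''\to0$ is exact. By the snake lemma, $E\to U\otimes\cO_Y$ is injective, and its cokernel $Q$ is an extension of $Q(U''_\bullet)$ by $Q(U'_\bullet)$. Lemma \ref{lem:hyp} gives $\Hom(I_{B^4/Y},Q)=0$. Hence $Q$ is a quotient of $U\otimes\cO_{B^4}$, and $Q\in\mathcal Q$. Now (R2) follows from Lemma \ref{lem:graded}.

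The sheaf $\EE(U_\bullet)$ is $\mu$-semistable of slope zero. Its saturated subsheaves of slope zero are its intersections with the $U'\otimes\cO_Y$. By \ref{say:Q}(3), such a subsheaf has Hilbert polynomial $\dim U'\cdot P_{\cO_Y}-\ell(U')\cdot P_{\cO_A}$. This gives (R3), and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{From torsion sheaves to stable bundles}

\begin{say}
Put $B'=B\times\PP^1$ and $J=J_0\boxtimes\cO(1)$, where $J_0=\cO_B(\varepsilon_1+\varepsilon_2+\varepsilon_3-\varepsilon_4)$. The bundle $J_0$ has degree two on $C$. It has no cohomology, because its derived direct image on $\PP^2$ is the ideal sheaf of a point. For $\mathcal G\in D(B)$ put $\mathcal G'=\operatorname{pr}_B^*\mathcal G^\vee\otimes J$. Define $L(\mathcal G)$ and $\Phi(\mathcal G)$ by
$$L(\mathcal G)\longrightarrow R\Gamma(\mathcal G')\otimes\cO_{B'}\longrightarrow\mathcal G'\longrightarrow L(\mathcal G)[1],\qquad\Phi(\mathcal G)=L(\mathcal G)^\vee[-1].$$
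This is a mutation in the sense of Bondal \cite{Bondal}. The cone can be taken at the level of kernels, so Grothendieck duality shows that $\Phi:D(B)\to D(B')$ is an integral functor defined over $\QQ$.
\end{say}

\begin{lem}\label{lem:Phi}
The functor $\Phi$ is fully faithful, and $\Phi(\cO_B)=J^{-1}$. For $\xi\in\Pic^0(C)$, the object $\Phi(\xi)$ is a vector bundle of rank four. It is the dual of
$$G_\xi=\ker\bigl(H^0(M_\xi)\otimes\cO_{B'}\to M_\xi\bigr),\qquad M_\xi=(\xi^{-1}\otimes N\otimes J_0|_C)\boxtimes\cO(1).$$
\end{lem}

\begin{proof}
Since $R\Gamma(\cO_{B'})=\CC$, we have $R\Gamma(L(\mathcal G))=0$. Since $\cO_{\PP^1}(-1)$ has no cohomology, we have $\RHom(\mathcal G',\cO_{B'})=0$. Applying the first vanishing and then the second,
$$\RHom(L(\mathcal G_1),L(\mathcal G_2))=\RHom(\mathcal G_1'[-1],L(\mathcal G_2))=\RHom(\mathcal G_1',\mathcal G_2')=\RHom(\mathcal G_2,\mathcal G_1).$$
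So $\Phi$ is fully faithful. For $\mathcal G=\cO_B$ we have $\mathcal G'=J$ and $L(\mathcal G)=J[-1]$. For $\mathcal G=\xi$ we have $\mathcal G'=M_\xi[-1]$. The line bundle $M_\xi$ on $C\times\PP^1$ has bidegree $(2,1)$, so it is globally generated, with $h^0=4$ and no higher cohomology. Thus $L(\xi)=G_\xi[-1]$. The sheaf $G_\xi$ is locally free, being an elementary modification along a divisor.
\end{proof}

Choose an ample divisor $H_0$ on $B$, and put $c=H_0\cdot C$ and $H_B=H_0+cC$. Polarize $B'$ by $H'=H_B+u$, where $u$ is the pull-back of a point of $\PP^1$.

\begin{lem}\label{lem:Gstable}
Every $G_\xi$ is $\mu$-stable with respect to $H'$.
\end{lem}

\begin{proof}
An effective divisor on $B'$ has class $D=D_B+ju$, with $D_B$ effective and $j\ge0$. Its degree is $2D_B\cdot H_B+jH_B^2$. In particular $C\times\PP^1$ has degree $2c$, and $\mu(G_\xi)=-2c/4$.

We claim that $h^0(D)\ge2$ implies $\deg D\ge2c$. If $j\ge1$ or $D_B\cdot C\ge1$, this follows from $H_B^2\ge2c^2$ or from $D_B\cdot H_B\ge c$. Otherwise the moving part of $|D_B|$ is nonzero, nef and orthogonal to $C$. By the Hodge index theorem it is proportional to $C$, and it is an integral multiple of $C$ because $C\cdot\varepsilon_1=1$. This contradicts $h^0(\cO_B(iC))=1$.

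Let $G'\subset G_\xi$ be saturated of rank $1\le\rho\le3$, and put $D=-c_1(G')$. The Pl\"ucker coordinates of $G'\subset H^0(M_\xi)\otimes\cO$ are sections of $\cO(D)$. If they are not all proportional, then $\deg D\ge2c$ by the claim. If they are, then $G'$ is the kernel of $W\otimes\cO\to M_\xi$ for a constant subspace $W$, and $D=C\times\PP^1$. In both cases $\mu(G')\le-2c/3<\mu(G_\xi)$.
\end{proof}

For a torsion free sheaf $E$ on a polarized $n$-fold we use the normalized slope
$$\nu(E)=\frac{n\,c_1(E)\cdot H^{n-1}}{\rk E\cdot H^n}.$$

\begin{lem}\label{lem:box}
Let $(X_i,H_i)$ be polarized smooth projective varieties, all with $H^1(\cO)=0$, and let $E_i$ be a $\mu$-stable bundle on $X_i$. Then $E=\boxtimes E_i$ is $\mu$-stable with respect to $\sum H_i$, and $\nu(E)=\sum\nu(E_i)$.
\end{lem}

\begin{proof}
Every divisor class on the product is a sum of classes from the factors. Expanding the intersection numbers gives $\nu(E')=\sum_i\nu(E'|_{X_i})$ for any nonzero $E'\subset E$, where $X_i$ denotes a general slice. On such a slice $E$ is a direct sum of copies of $E_i$. So $\nu(E'|_{X_i})\le\nu(E_i)$, and equality forces the general fiber of $E'$ to be invariant under the endomorphisms of the fiber of $E_i$. If this holds for all $i$, then $E'$ has the same rank as $E$.
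\end{proof}

\begin{say}\label{say:X0}
Let $\Phi_4:D(B^4)\to D((B')^4)$ be the integral functor whose kernel is the external product of four copies of the kernel of $\Phi$. It sends an external product to the external product of the transforms. External products generate $D(B^4)$, so $\Phi_4$ is fully faithful by the K\"unneth formula. On the rational variety
$$X_0=(B')^4\times\PP^1,$$
which has dimension $13$, put
$$F=\Phi_4(\cO)\boxtimes\cO,\qquad\Psi(Q)=\Phi_4(Q)\boxtimes\cO(-2),\qquad S_\xi=\Psi(\xi)\quad(\xi\in\Pic^0(A)).$$
Then $F$ is a line bundle, and the $S_\xi$ are vector bundles of rank $256$ forming one family over $\Pic^0(A)$. Write $S_\chi$ for $S_{N_\chi}$. The functor $\Psi$ is exact on $\mathcal Q$, with values in vector bundles.

For $Q,Q'\in\mathcal Q$, the K\"unneth formula gives
\begin{equation}\label{eq:ext}
\begin{aligned}
&\Ext^i(\Psi Q,\Psi Q')=\Ext^i(Q,Q'),&&\Ext^i(F,\Psi Q)=\Ext^{i-1}(\cO,Q),\\
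&\Ext^i(\Psi Q,F)=0\ \ (i<4),&&\Ext^1(F,F)=0 .
\end{aligned}
\end{equation}
The second formula uses the generator of $H^1(\PP^1,\cO(-2))$. The third holds because $A$ has codimension four in $B^4$.

For $(U,Q,\varphi)\in\mathcal A$, take the external product of $U\otimes\Phi_4(\cO)$ with the sequence $0\to\cO(-2)\to\cO(-1)^{\oplus2}\to\cO\to0$, and push it out along $\Psi(\varphi)$. We obtain an extension of vector bundles
\begin{equation}\label{eq:E}
0\longrightarrow\Psi(Q)\longrightarrow\EE(U,Q,\varphi)\longrightarrow U\otimes F\longrightarrow0,
\end{equation}
whose class corresponds to $\varphi$ under \eqref{eq:ext}. The functor $\EE$ is exact.

For a filtered space over $T$ we apply the same construction, relatively over $T$, to $U\boxtimes\cO\to Q(U_\bullet)$. By \ref{say:Q}(1) the result $\EE(U_\bullet)$ is a vector bundle on $T\times X_0$. Its formation commutes with pull-back and with restriction of scalars.
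\end{say}

\begin{prop}\label{prop:equiv}
The functor $\EE$ is an equivalence from $\mathcal A$ to the category of iterated extensions of $F$ and the $S_\chi$.
\end{prop}

\begin{proof}
Since $\Hom(\Psi Q,F)=0$, a map between two extensions \eqref{eq:E} induces maps on $U$ and on $Q$. These are compatible with the extension classes, so they form a morphism of triples. The morphism determines the map because $\Hom(F,\Psi Q)=0$. Hence $\EE$ is fully faithful.

Since $\Ext^1(S_\chi,F)=0$, the factors of an iterated extension can be reordered so that all the $S_\chi$ come first. They then form a subbundle, which is of the form $\Psi(Q)$ by the first formula of \eqref{eq:ext}. The quotient is $U\otimes F$ by the last formula, and the extension class comes from some $\varphi$ by the second.
\end{proof}

\section{Murphy's law: general cases}

\begin{say} {\sl The polarization}.\label{say:pol}
Let $V$ be as in Theorem \ref{thm:A}, and put $X=X_0\times V$. We pull all our bundles back to $X$ without changing their names.

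On $B'$ there is a nonzero map $\Phi(\cO_B)\to\Phi(\cO_C)$ from a line bundle to a $\mu$-stable bundle of rank four. Hence the rational number $\epsilon=\nu(\Phi(\cO_C))-\nu(\Phi(\cO_B))$ is positive. Give each factor $B'$ the polarization $H'$, give the last factor $\PP^1$ of $X_0$ the polarization of degree $1/(2\epsilon)$, and give $V$ any polarization. By Lemmas \ref{lem:Gstable} and \ref{lem:box}, every $S_\xi$ is $\mu$-stable, and
$$\nu(S_\xi)-\nu(F)=4\epsilon-2\cdot2\epsilon=0 .$$
Let $H$ be a very ample multiple of this polarization.
\end{say}

\begin{say} {\sl The complete intersection}.\label{say:ci}
We choose integers $a_1,\dots,a_{13}$ one after the other, each large compared with the previous ones. Let $Y_i\in|a_iH|$ be hypersurfaces over a field $k\subset\CC$ such that each $Y_1\cap\dots\cap Y_j$ is smooth of codimension $j$. Let $Y$ be their intersection, of dimension $d=\dim V\ge2$. The $a_i$ can be chosen so that, for every such $Y$, the following hold.
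\begin{enumerate}
\item Every $S_\xi|_Y$ is $\mu$-stable.
\item If $E$ and $E'$ are iterated extensions of $F$ and the $S_\chi$, then restriction $\Ext^i_{X_0}(E,E')\to\Ext^i_Y(E|_Y,E'|_Y)$ is bijective for $i=0,1$.
\end{enumerate}

For (1) we use the restriction theorem of Bogomolov and Langer \cite[Theorem 5.2]{Langer} thirteen times. It says that a $\mu$-stable bundle on a smooth projective $n$-fold, $n\ge2$, remains $\mu$-stable on every smooth member of $|aH|$, once $a$ exceeds a bound depending only on $H^n$, the rank and the discriminant. These numbers are the same for all $\xi$.

For (2), we may first replace $X_0$ by $X$, since $H^1(\cO_V)=0$. As $E$ and $E'$ run through $F$ and the $S_\xi$, the bundles $E^\vee\otimes E'$ form a bounded family. By Serre duality and Serre vanishing there is $a_0$ such that
\begin{equation}\label{eq:serre}
H^i\bigl(X,E^\vee\otimes E'(-aH)\bigr)=0\qquad\text{for }i<\dim X,\ a\ge a_0 .
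\end{equation}
This vanishing is preserved under extensions in $E$ and in $E'$. So it holds, with the same $a_0$, for all iterated extensions, whatever their rank. Take all $a_i\ge a_0$. The Koszul resolution of $I_Y$ then gives $H^i(X,I_Y\otimes E^\vee\otimes E')=0$ for $i\le2$, and (2) follows.
\end{say}

\begin{say} {\sl The twist}.\label{say:twist}
Let $p_F$ and $p_S$ be the Hilbert polynomials of $F|_Y$ and $S_\xi|_Y$, divided by the ranks. They agree in degrees $d$ and $d-1$. The class $\delta=c_1(F)-\frac1{256}c_1(S_\xi)$ satisfies $\delta\cdot H^{\dim X-1}=0$, and it has degree two on the last factor $\PP^1$ of $X_0$. By the Hodge index theorem, $\delta^2\cdot H^{\dim X-2}<0$.

Tensor all our bundles by a line bundle $\Lambda$ of class $-256j\delta$. By Riemann--Roch, this adds a positive multiple of $-j\,\delta^2\cdot H^{\dim X-2}$ to the coefficient of $t^{d-2}$ in $p_F-p_S$. It affects neither the $\Ext$ groups nor $\mu$-stability, and the slopes stay equal. We fix $j$ large and absorb $\Lambda$ into the notation. Then
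$$p_F(t)>p_S(t)\qquad\text{for }t\gg0 .$$
\end{say}

Let $\mathcal E_Y$ be the category of iterated extensions of $F|_Y$ and the $S_\chi|_Y$. By Proposition \ref{prop:equiv} and \ref{say:ci}(2), the functor $\EE(\ )|_Y$ is an equivalence $\mathcal A\to\mathcal E_Y$. By \ref{say:ringel}, the category $\mathcal E_Y$ is closed under kernels and cokernels. Its objects are $\mu$-semistable bundles, all of the same slope $\mu$.

\begin{lem}\label{lem:sat}
Let $E\in\mathcal E_Y$, and let $E'\subset E$ be a saturated subsheaf of slope $\mu$. Then $E'\in\mathcal E_Y$.
\end{lem}

\begin{proof}
We use induction on the length of $E$. Let $S\subset E$ be a simple subobject. It is a $\mu$-stable subbundle, and $E/S\in\mathcal E_Y$.

Suppose that $E'\cap S\ne0$. Since $E'+S$ has slope at most $\mu$, the intersection $E'\cap S$ has slope at least $\mu$. It is saturated in $S$, so it equals $S$. Then $E'/S$ is zero or is saturated of slope $\mu$ in $E/S$, and we conclude by induction.

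Suppose that $E'\cap S=0$. Then $E'$ embeds in $E/S$. Its saturation there has slope at most $\mu$, so it agrees with $E'$ outside codimension two. But $E'$ is reflexive, being saturated in a vector bundle. Hence $E'$ is already saturated in $E/S$, and again we conclude by induction.
\end{proof}

\begin{thm}\label{thm:ci}
Every complete intersection $(Y,H|_Y)$ as in \ref{say:ci} realizes every projective $\QQ$-scheme $Z$ by vector bundles, namely by the family $\EE(U^Z_\bullet)|_{Z\times Y}$.
\end{thm}

\begin{proof}
We check the conditions of \ref{say:axioms}. An extension of two triples with surjective $\varphi$ again has surjective $\varphi$, and $\mathcal E_Y$ is closed under extensions. So (R1) and (R2) follow from the equivalence $\mathcal A\simeq\mathcal E_Y$ and Lemma \ref{lem:graded}.

The bundle attached to a triple $(U',Q',\varphi')$, with $Q'$ of length $l'$, has Hilbert polynomial $\dim U'\cdot p_F+256\,l'\,p_S$. Dividing by the rank gives
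$$p_S+\frac{\dim U'}{\dim U'+256\,l'}\,(p_F-p_S),$$
which is strictly increasing in $\dim U'/l'$ by \ref{say:twist}.

Let $U_\bullet$ be stable and $E=\EE(U_\bullet)|_Y$. Since $E$ is $\mu$-semistable, we need only test its proper nonzero saturated subsheaves of slope $\mu$. By Lemma \ref{lem:sat}, these come from proper nonzero subobjects $(U',Q')$ of $(U,Q(U_\bullet))$. We have $U'\ne U$, because $\varphi$ is surjective. If $U'=0$, then $\dim U'/l'=0$. Otherwise $l'\ge\ell(U')$ by \ref{say:Q}(3). In both cases
$$\dim U'/l'<\dim U/\ell(U).$$
So $E$ is stable. This proves (R3), and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Bertini's theorem there are hypersurfaces as in \ref{say:ci} with $k=\QQ$. Thirteen ample hypersurfaces meet on every fiber $X_0$ of $X\to V$. So $Y\to V$ is surjective, and hence generically finite. By the Lefschetz theorem, $Y$ is geometrically connected and $\pi_1(Y)=\pi_1(X)=\pi_1(V)$. Its canonical bundle is ample when the $a_i$ are large. Now apply Theorem \ref{thm:ci}. The first assertion is the case $V=\PP^2$.
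\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
The schemes $M_Y(P)$ are defined over $\QQ$, so their connected components are defined over $\overline{\QQ}$. Conversely, let $Z$ be projective over a number field $k\subset\CC$. Then $Z$ is also projective over $\QQ$, and $Z\times_k\CC$ is open and closed in $Z\times_\QQ\CC$. This proves (1).

For (2), realize $\Spec k$ for an arbitrary number field $k$. We obtain reduced isolated points of the moduli space, that is, stable bundles with $\Ext^1(E,E)=0$. The Galois group permutes them as it permutes the embeddings of $k$.

For (3), every finitely presented group is the fundamental group of a complex projective variety \cite{Simpson11}. By spreading out and generic topological triviality, that variety is homeomorphic to one defined over $\overline{\QQ}$. Now use (1).
\end{proof}

\section{The universal moduli space $M(\mathcal Y/T,P)\to T$}

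Let $T\subset\prod_i|a_iH|$ be the open set of tuples of hypersurfaces allowed in \ref{say:ci}, and let $\mathcal Y\to T$ be the family of their intersections. Let $M(\mathcal Y/T,P)\to T$ be Simpson's relative moduli space.

\begin{thm}\label{thm:family}
For every nonempty projective $\QQ$-scheme $Z$ there is a polynomial $P$ such that $Z\times T$ is isomorphic, over $T$, to an open and closed subscheme of $M(\mathcal Y/T,P)$.
\end{thm}

\begin{proof}
The choices in \ref{say:pol}--\ref{say:twist} do not depend on the point of $T$. So the bundle $\EE(U^Z_\bullet)$ on $Z\times X$ defines a $T$-morphism $Z\times T\to M(\mathcal Y/T,P)$. In characteristic zero the formation of the moduli space commutes with base change. By Theorem \ref{thm:ci}, the morphism is an open immersion on every complex fiber. Its source is flat over $T$, so it is \'etale by the fiberwise criterion. It is also injective on geometric points and proper. Hence it is an open and closed immersion.
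\end{proof}

\begin{rem}
Theorem \ref{thm:A} describes components, and $M_Y(P)$ may have others besides those of $Z$. Our bundles are Gieseker stable but only $\mu$-semistable. Their rank grows with $Z$, so there is no conflict with the irreducibility theorems of \cite{GieserkerLi} and \cite{OGrady}. The dimension two cannot be lowered, since moduli spaces on a smooth curve are irreducible and normal.

We do not know whether a surface of Picard number one, or a projective space, can realize every projective scheme. Nor do we know whether an analogue holds over $\overline{\mathbb F}_p$. There every line bundle of degree zero on $C$ is torsion, and the proof of Lemma \ref{lem:graded} breaks down.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bondal} A. Bondal, {\it Representations of associative algebras and coherent sheaves}, Math. USSR Izv. {\bf 34} (1990).

\bibitem{CH} I. Coskun and J. Huizenga, {\it Interpolation and moduli spaces of vector bundles on very general blowups of $\PP^2$}, \'Epijournal G\'eom. Alg\'ebrique {\bf 8} (2024).

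\bibitem{CHK} I. Coskun, J. Huizenga and J. Kopper, {\it Disconnected moduli spaces of stable bundles on surfaces}, arXiv:2105.04997.

\bibitem{Erman} D. Erman, {\it Murphy's law for Hilbert function strata in the Hilbert scheme of points}, Math. Res. Lett. {\bf 19} (2012).

\bibitem{GieserkerLi} D. Gieseker and J. Li, {\it Moduli of high rank vector bundles over surfaces}, J. Amer. Math. Soc. {\bf 9} (1996).

\bibitem{Hu} Y. Hu, {\it Relative geometric invariant theory and universal moduli spaces}, Internat. J. Math. {\bf 7} (1996).

\bibitem{HL} D. Huybrechts and M. Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Langer} A. Langer, {\it Semistable sheaves in positive characteristic}, Ann. of Math. {\bf 159} (2004).

\bibitem{OGrady} K. O'Grady, {\it Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. {\bf 123} (1996).

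\bibitem{Payne} S. Payne, {\it Moduli of toric vector bundles}, Compos. Math. {\bf 144} (2008).

\bibitem{RZ} F. Reede and Z. Zhang, {\it Examples of smooth components of moduli spaces of stable sheaves}, arXiv:1908.00368.

\bibitem{Reichstein} Z. Reichstein, {\it Stability and equivariant maps}, Invent. Math. {\bf 96} (1989).

\bibitem{Reineke} M. Reineke, {\it Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory {\bf 16} (2013).

\bibitem{Ringel} C. M. Ringel, {\it Representations of $K$-species and bimodules}, J. Algebra {\bf 41} (1976).

\bibitem{Simpson94} C. Simpson, {\it Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES {\bf 79} (1994).

\bibitem{Simpson11} C. Simpson, {\it Local systems on proper algebraic $V$-manifolds}, Pure Appl. Math. Q. {\bf 7} (2011).

\bibitem{TV} A. Tikhomirov and D. Vassiliev, {\it Moduli of rank two semistable sheaves on rational Fano threefolds of the main series}, arXiv:2405.20460.

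\bibitem{Vakil} R. Vakil, {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006).

\end{thebibliography}

\end{document}
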